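\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\ep}{\epsilon}
\newcommand{\si}{\Sigma}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title[Intrinsic metrics and bounded mean curvature]{The intrinsic metric of a submanifold\\ of bounded mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\si$ be a complete minimal submanifold of $\R^n$ with density $\Theta$ at infinity. We show that $\si$ is a union of polynomially many (in $\Theta$) closed sets, on each of which the intrinsic and extrinsic distances agree up to a factor $1+\ep$. We also show that, after adding $O(1+\log\Theta)$ coordinates, $\si$ with its intrinsic metric embeds in Euclidean space with distortion $O(1+\log\Theta)$. Both logarithmic bounds are optimal.

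The same results hold for closed submanifolds of bounded mean curvature and volume, for the corresponding integral varifolds, and for closed surfaces of bounded Willmore energy. The constants depend on neither the topology nor the codimension.

As a consequence we obtain a compactness theorem in every dimension, with no bound on the genus. The limit is rectifiable, the limit measure has integer density, and the limit map preserves lengths. This answers in particular a question of Gadgil and Seshadri.
\end{abstract}

\maketitle

\section{Introduction}

Bounds on mean curvature and volume control a submanifold as a measure in the ambient space, by the work of Allard~\cite{al}. Much less is known about what they imply for the distance measured inside the submanifold. They give no lower bound on the Ricci curvature and no bound on the topology. Many sheets may lie close together, joined by necks and branch points at all scales.

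For surfaces of fixed genus, Gadgil and Seshadri~\cite{gs} showed that suitable parametrisations subconverge uniformly, and that the intrinsic distances subconverge to a pseudo-metric of box dimension two. They left open whether its Hausdorff dimension is two. In this paper we describe the intrinsic metric, and its limits, in every dimension and without any topological hypothesis.

Let $f:\si\to\R^n$ be a smooth immersion of a connected $m$-manifold without boundary, $m\geq2$. Let $d$, $\mu$ and $H$ be the induced distance, the volume measure and the mean curvature vector. We consider three cases, and attach a scale-invariant number $\Theta\geq 1$ to each.
\begin{enumerate}
\item[(a)] $\si$ is complete and minimal, and $\Theta=\lim_{r\to\infty}\mu(B(x,r))/(\omega_mr^m)$ is finite.
\item[(b)] $\si$ is closed, $|H|\leq h$, and $\Theta=(eh/m)^m\mu(\si)/\omega_m$.
\item[(c)] $\si$ is a closed surface, and $\Theta=\pi^{-1}\int|H|^2\,d\mu$.
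\end{enumerate}
The balls in (a) are intrinsic, so $\Theta$ is at most the usual density at infinity. In (a) and (b) we also allow $\si$ to be the connected support of an integral varifold in $\R^n$, with its geodesic distance and weight measure (see Appendix~\ref{S:var}). For instance, a connected complex algebraic variety of pure dimension in $\C^n$ falls under (a), with $\Theta$ at most its degree.

Our main result says that $f$ is almost distance preserving on each of a bounded number of sets, which cover all of $\si$.

\begin{theorem}\label{pieces}
For every $\ep\in(0,1)$ there is a constant $C=C(m,\ep)$ such that, in each of the cases (a)--(c), $\si$ is a union of at most $\Theta^{C}$ closed sets $\si^i$ with
$$(1-\ep)\,d(x,y)\leq|f(x)-f(y)|\leq d(x,y)\qquad\text{for all }x,y\in\si^i.$$
\end{theorem}

The second result describes the whole metric at once. It is an analogue of Bourgain's embedding theorem, with the density playing the role of the number of points.

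\begin{theorem}\label{embed}
There is a constant $C=C(m)$ such that, in each of the cases (a)--(c), there is a map $G:\si\to\R^D$ with $D\leq C(1+\log\Theta)$ for which $F=(f,G)$ satisfies
$$\tfrac12\,d(x,y)\leq|F(x)-F(y)|\leq C(1+\log\Theta)\,d(x,y)\qquad\text{for all }x,y\in\si.$$
\end{theorem}

These estimates are uniform, so they pass to limits. We write $\HH^s$ for Hausdorff measure.

\begin{theorem}\label{limit}
Let $f_j:\si_j\to M$ be immersions of closed connected $m$-manifolds into a closed Riemannian manifold, with uniformly bounded volume. Assume either that $\sup|H_j|$ is uniformly bounded, or that $m=2$ and $\int|H_j|^2$ is uniformly bounded. Then a subsequence of $(\si_j,d_j,\mu_j)$ converges in the measured Gromov--Hausdorff sense to a compact geodesic space $(X,d,\mu)$, and the maps $f_j$ converge to a map $f:X\to M$. Moreover, the following hold.
\begin{enumerate}
\item $X$ has a bi-Lipschitz embedding in a Euclidean space. For every $\ep>0$, it is a finite union of closed sets on each of which $f$ is $(1+\ep)$-bi-Lipschitz.
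\item $f$ preserves the length of every curve. For every $s>0$ and every Borel set $E\subset X$,
\begin{equation}\label{area}
\HH^s(E)=\int_M\#\bigl(E\cap f^{-1}(y)\bigr)\,d\HH^s(y).
\end{equation}
\item Suppose $X$ is not a point, which is automatic if $\sup|H_j|$ is bounded. Then $X$ is Ahlfors $m$-regular and countably $m$-rectifiable, and $\mu=\vartheta\,\HH^m$ for a bounded function $\vartheta$ with values in the positive integers.
\end{enumerate}
\end{theorem}

\begin{corollary}
The limiting pseudo-metric of \cite[Theorem 1.2]{gs} has Hausdorff dimension two. The associated metric space is rectifiable and has finite, positive $\HH^2$-measure.
\end{corollary}
\begin{proof}
The pseudo-metric is a uniform limit of the intrinsic distances. The associated metric space is therefore the Gromov--Hausdorff limit of the surfaces, and Theorem~\ref{limit}(3) applies.
\end{proof}

The assertion about dimension needs only the volume bounds of Section~\ref{S:monot}. Theorems~\ref{pieces} and~\ref{embed} need more: Laakso~\cite{la} constructed an Ahlfors regular plane with no bi-Lipschitz embedding in Hilbert space.

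Two families of examples complete the picture. The first shows that both bounds in Theorem~\ref{embed} are optimal, and that Theorem~\ref{pieces} is optimal up to the exponent.

\begin{theorem}\label{sharp}
In each of the cases (a)--(c) there are, for arbitrarily large $k$, surfaces with $\Theta\leq Ck$ and the following properties. Every embedding in Hilbert space has distortion at least $c\log k$. An embedding in $\R^D$ of distortion at most $A\log k$ has $D\geq c(A)\log k$. For $\ep\leq1/2$, at least $k$ sets are needed in Theorem~\ref{pieces}.
\end{theorem}

The second shows that the parametrised compactness theorem of~\cite{gs} is special to dimension two.

\begin{theorem}\label{noparam}
For every $m\geq3$ there are a closed $m$-manifold $\si$ and immersions $f_j$ of $\si$ into a fixed flat torus, with bounded volume and $\sup|H_j|\to0$, such that for no choice of homeomorphisms $\varphi_j$ of $\si$ does a subsequence of $f_j\circ\varphi_j$ converge uniformly.
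\end{theorem}

We now discuss earlier work. Topping~\cite{to} bounded the intrinsic diameter by $\int|H|^{m-1}$. Menne~\cite{me} proved that the geodesic distance on a varifold with connected support, density at least one and $H\in L^m_{\rm loc}$ is continuous, although it need not be H\"older continuous. The closest work is that of Florit-Simon~\cite{fs} on intrinsic and extrinsic area bounds. Starting from a computation of Yau~\cite{ya}, he records the error term in the monotonicity formula for intrinsic balls, and deduces a chord-arc estimate where the density is pinched. That error term is our starting point as well.

For surfaces of bounded Willmore energy, limits have been studied under a genus bound by Chen and Li~\cite{cl}, and under a small total curvature hypothesis by Sun and Zhou~\cite{sz}. Bi and Zhou~\cite{bz} obtain bi-Lipschitz charts when the energy is small and the density is close to one.

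For subanalytic sets, decompositions like that of Theorem~\ref{pieces} are due to Kurdyka~\cite{ku} and Kurdyka--Orro~\cite{ko}. Birbrair and Mostowski~\cite{bm} used such decompositions to embed the inner metric of a compact semialgebraic set in Euclidean space. These proofs rest on stratifications, which are not available here. Guo and Williams~\cite{gw} proved an embedding theorem for branched coverings of bounded length distortion. The decomposition of a general Lipschitz map due to Jones~\cite{jo} has to discard a part of the domain, whereas Theorem~\ref{pieces} discards nothing.

For metric spaces with $k$ points, distortion $O(\log k)$ is due to Bourgain~\cite{bo}. Its optimality for expanders is due to Linial, London and Rabinovich~\cite{llr}, and the optimal dimension to Abraham, Bartal and Neiman~\cite{abn}. We borrow two ideas from this subject. One is to charge each scale with the logarithm of a volume ratio~\cite{klmn,abn}. The other is to combine random projections~\cite{jl} with the local lemma, as in~\cite{nn}.

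\subsection*{Outline of the proofs}
Call two points \emph{folded} if $f$ shortens their distance by a definite factor. In Section~\ref{S:monot} we construct a density $\theta(x,r)\in[1,\Theta]$ which increases with $r$. If $x$ and $y$ are folded, then near the scale $d(x,y)$ the density at $x$ gains a definite fraction of the density \emph{at $y$}. Theorems~\ref{pieces} and~\ref{embed} use only this fact and a packing inequality.

For Theorem~\ref{pieces} we must colour $\si$ so that folded points get different colours. Folding occurs at arbitrarily many scales, so we cannot use new colours at each scale. Instead we give each point of a net a palette, whose size is a fixed power of its density. On passing to a finer net, a point gives up the colours taken by the points folded with it. The drop in its density pays for this loss (Section~\ref{S:colour}).

For Theorem~\ref{embed} we construct, at each scale, a map to Hilbert space which separates the folded pairs (Section~\ref{S:unfold}). Its Lipschitz constant at $x$ is bounded by the increment of $\log\theta(x,\cdot)$ near that scale, and these increments add up to $O(\log\Theta)$. We reduce the dimension in Section~\ref{S:embed}. Limits are treated in Section~\ref{S:limit} and the examples in Section~\ref{S:ex}.

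\subsection*{A word on notation}
$B(x,r)$ is the open ball for the distance $d$, and $\omega_m$ is the volume of the unit ball of $\R^m$. The vector $H$ is the trace of the second fundamental form. A set is \emph{$s$-separated} if distinct points in it are at distance at least $s$. In Sections~\ref{S:unfold} and~\ref{S:embed}, the constants $C$ depend only on the exponent $\kappa$ defined below.

\section{Preliminaries}

\subsection{Densities}
Let $(X,d)$ be a metric space and let $f:X\to\R^n$ be $1$-Lipschitz. For $\ep\in(0,1)$, a pair $x,y$ is \emph{$\ep$-folded} if $|f(x)-f(y)|<(1-\ep)d(x,y)$.

\begin{definition}\label{density}
A function $\theta:X\times(0,\infty)\to[1,\Theta]$, non-decreasing in its second variable, is a \emph{density of exponent $\kappa\geq1$} if the following holds. Let $x\in X$ and $0<s\leq r$, and let $\{y_i\}$ be a finite $2s$-separated set with $d(x,y_i)+s\leq r$ for all $i$. Then
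\begin{equation}\tag{P}
\sum_i\theta(y_i,s)\leq(r/s)^\kappa\,\theta(x,r).
\end{equation}
If in addition each pair $x,y_i$ is $\ep$-folded and $d(x,y_i)\geq5s/\ep$, then
\begin{equation}\tag{G}
\theta(x,r)-\theta(x,s)\geq\frac\ep5\,(s/r)^\kappa\sum_i\theta(y_i,s).
\end{equation}
\end{definition}

A density restricts to a density on any subset. This will allow us to work with finite spaces.

\subsection{Weighted nets}

\begin{lemma}\label{net}
Let $Y$ be a finite metric space, $t:Y\to\R$ a function and $s>0$. There is an $s$-separated set $Y'\subset Y$ such that every $x\in Y$ has a \emph{parent} $x^+\in Y'$ with $d(x,x^+)<s$ and $t(x^+)\geq t(x)$.
\end{lemma}
\begin{proof}
Go through $Y$ in order of decreasing $t$. Keep a point if its distance from every point already kept is at least $s$.
\end{proof}

\subsection{Standard results}\label{standard}
We shall use the following facts.

\emph{Kirszbraun's theorem} \cite[2.10.43]{fe}. A Lipschitz map from a subset of one Euclidean space to another extends to the whole space with the same Lipschitz constant.

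\emph{The Lov\'asz local lemma} \cite[Chapter 5]{as}. Consider finitely many events, each of probability at most $p$. Suppose that each is independent of a family consisting of all but at most $\Delta$ of the events, itself counted among the exceptions. If $ep\Delta\leq1$, then with positive probability none of the events occurs.

\emph{Gaussian estimates.} Let $\Gamma$ be a matrix with $D$ rows and independent $N(0,1/D)$ entries. For fixed vectors $v$ and $z$,
\begin{equation}\label{gauss}
\mathbb P\bigl(|\Gamma v|>2|v|\bigr)\leq2^{-D},\qquad
\mathbb P\bigl(|z+\Gamma v|<|v|/25\bigr)\leq2^{-D}.
\end{equation}
Indeed, the second probability is largest for $z=0$, and the upper and lower tails of $\chi_D^2/D$ at $t$ are at most $(te^{1-t})^{D/2}$.

\emph{Allard's compactness theorem} \cite[6.4]{al}. A sequence of integral $m$-varifolds in an open subset of $\R^n$, with bounded mass and bounded first variation, has a subsequence converging to an integral varifold.

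\section{A monotonicity lemma for intrinsic balls}\label{S:monot}

\begin{lemma}\label{monot}
In each of the cases (a)--(c), $(\si,d,f)$ has a density with values in $[1,\Theta]$. The exponent is $m$ in (a) and (b), and $4$ in (c).
\end{lemma}

\begin{proof}
Fix $x\in\si$ and put $\rho=d(x,\cdot)$, $Z=f-f(x)$ and $\sigma=|Z|\leq\rho$. Let $\phi$ be a Lipschitz function with compact support in $[0,\infty)$. The first variation formula for the field $\phi(\rho)Z$ reads
\begin{equation}\label{first}
\int\Bigl(m\phi(\rho)+\phi'(\rho)\langle\nabla\rho,Z\rangle+\phi(\rho)\langle H,Z\rangle\Bigr)d\mu=0.
\end{equation}

In the setting of Definition~\ref{density}, the balls $B(y_i,s)$ are disjoint and lie in $B(x,r)$. Under the hypotheses of (G), on $B(y_i,s)$ we have $\rho-\sigma\geq\ep\, d(x,y_i)-2s$ and $\rho\leq d(x,y_i)+s$. Hence
\begin{equation}\label{defect}
s\leq\rho<r\quad\text{and}\quad\rho-\sigma\geq\ep\rho/2\qquad\text{on }B(y_i,s).
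\end{equation}

\emph{Cases (a) and (b).} In case (a) put $h=0$ and $m/h=\infty$. Let $w(t)=\omega_mt^me^{-ht}$ for $t\leq m/h$, and extend $w$ as a constant for $t\geq m/h$. Then $w$ is non-decreasing and $w(t)/t^m$ is non-increasing. Put
$$V(t)=\mu(B(x,t)),\qquad\theta(x,t)=V(t)/w(t).$$
For non-increasing $\phi$ of class $C^1$, \eqref{first} gives
\begin{equation}\label{weak}
m\int\phi(\rho)\,d\mu\leq\int\bigl(-\phi'(\rho)+h\phi(\rho)\bigr)\,\sigma\,d\mu.
\end{equation}
Let $\beta$ be the image under $\rho$ of the measure $(\rho-\sigma)\mu$. The function $-\phi'$ can be any non-negative test function on $(0,\infty)$. So by Fubini's theorem, \eqref{weak} implies the inequality of measures
\begin{equation}\label{measures}
d\beta\leq t\,dV-(m-ht)V\,dt.
\end{equation}
For $t<m/h$ the right side equals $tw\,d(V/w)$. For $t\geq m/h$ we have trivially $d\beta\leq t\,dV=tw\,d(V/w)$. Therefore
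\begin{equation}\label{mono}
\theta(x,r)-\theta(x,s)\geq\int_{\{s\leq\rho<r\}}\frac{\rho-\sigma}{\rho\,w(\rho)}\,d\mu.
\end{equation}
Thus $\theta(x,\cdot)$ is non-decreasing. Its limits at $0$ and $\infty$ are $1$ and $\Theta$. Since $w(r)\leq(r/s)^mw(s)$, property (P) follows from the disjointness of the balls, and (G) follows from \eqref{defect} and \eqref{mono}.

\emph{Case (c).} We adapt Simon's monotonicity formula~\cite{si} to intrinsic balls. For $a\in\R^n$ and $t>0$ consider the function
$$Q_{a,t}=t^{-2}\bigl(1+\tfrac12\langle H,f-a\rangle\bigr)+|H|^2$$
on $\si$, and put $\theta(x,t)=\pi^{-1}\int_{B(x,t)}Q_{f(x),t}\,d\mu$. The limits of $\theta(x,\cdot)$ at $0$ and $\infty$ are again $1$ and $\Theta$. Wherever $|f-a|\leq t$ we have
\begin{equation}\label{comp}
\tfrac34\bigl(t^{-2}+|H|^2\bigr)\leq Q_{a,t}\leq\tfrac54\bigl(t^{-2}+|H|^2\bigr).
\end{equation}

To prove (P), fix a point of $B(y_i,s)$. As $t$ goes from $s$ to $r$, move $a$ linearly from $f(y_i)$ to $f(x)$. Its speed is at most one, so $|f-a|\leq t$ throughout. By \eqref{comp},
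$$t\Bigl|\frac{d}{dt}Q_{a,t}\Bigr|\leq\frac2{t^2}+\frac{3|H|}{2t}\leq4Q_{a,t}.$$
Hence $Q_{f(y_i),s}\leq(r/s)^4Q_{f(x),r}$ on $B(y_i,s)$. Integrating and summing gives (P).

Next take $\phi(t)=(\max(t,s)^{-2}-r^{-2})_+$ in \eqref{first}. This gives
$$\pi\bigl(\theta(x,r)-\theta(x,s)\bigr)=\int_{\{s\leq\rho<r\}}\Bigl(\frac1{\rho^2}-\frac{\langle\nabla\rho,Z\rangle}{\rho^3}+\frac{\langle H,Z\rangle}{2\rho^2}+|H|^2\Bigr)d\mu.$$
Split $Z$ into its tangential and normal parts. Since $2\rho\langle\nabla\rho,Z\rangle\leq\rho^2+|Z^T|^2$ and $H$ is normal, the integrand is at least
$$\frac{\rho^2-\sigma^2+|Z^\perp|^2}{2\rho^4}-\frac{|H||Z^\perp|}{2\rho^2}+|H|^2\ \geq\ \frac{\rho^2-\sigma^2}{2\rho^4}+\frac78|H|^2.$$
So $\theta(x,\cdot)$ is non-decreasing. By \eqref{defect} and \eqref{comp}, on $B(y_i,s)$ the last expression is at least
$$\frac\ep4\bigl(r^{-2}+|H|^2\bigr)\geq\frac\ep5(s/r)^2\,Q_{f(y_i),s}.$$
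This proves (G).
\end{proof}

\section{Palettes and the proof of Theorem~\ref{pieces}}\label{S:colour}

By Lemma~\ref{monot}, it suffices to prove the following.

\begin{theorem}\label{colour}
Suppose $(X,d,f)$ has a density of exponent $\kappa$ with values in $[1,\Theta]$. Given $\ep\in(0,1)$, put
$$L=40/\ep,\qquad J=\lceil\log_2(3L)\rceil,\qquad K=2^J,\qquad a=10K^\kappa/\ep.$$
Then $X$ is a union of at most $\Theta^{aJ}$ closed sets, none of which contains an $\ep$-folded pair.
\end{theorem}

\begin{proof}
If a set contains no $\ep$-folded pair, neither does its closure. So we need only colour the graph of $\ep$-folded pairs with $\lfloor\Theta^a\rfloor^J$ colours. A graph can be coloured with a given finite number of colours if all its finite subgraphs can. We may therefore assume that $X$ is finite.

For distinct $x,y$ there is a unique integer $i$ with $L2^i\leq d(x,y)<L2^{i+1}$. Call $i\bmod J$ the \emph{class} of the pair. For each class we shall find a colouring with $\lfloor\Theta^a\rfloor$ colours which separates the $\ep$-folded pairs of that class. The product of these $J$ colourings is then the required one.

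\emph{The nets.} Fix a class. Choose $i_0$ in it so that all non-zero distances in $X$ are at least $L2^{i_0}$. For $k\geq0$ put
$$s_k=2^{i_0}K^k,\qquad t_k(x)=\theta(x,s_k).$$
Let $Y_0=X$. Obtain $Y_{k+1}$ from $Y_k$ by Lemma~\ref{net}, with weight $t_{k+1}$ and separation $2s_{k+1}$. Then $Y_k$ is $2s_k$-separated, and it is a single point for large $k$. By taking parents repeatedly, each $x\in X$ acquires an \emph{ancestor} in $Y_k$, at distance at most $4s_k$ from $x$.

Call $p,q\in Y_k$ \emph{neighbours} if they are $(\ep/2)$-folded and
$$10s_k/\ep\leq d(p,q)\leq(K-1)s_k.$$
Property (G), applied with $\ep/2$, $s=s_k$ and $r=s_{k+1}$, gives
\begin{equation}\label{budget}
\sum_{q\text{ a neighbour of }p}t_k(q)\leq a\bigl(t_{k+1}(p)-t_k(p)\bigr).
\end{equation}

\emph{The palettes.} We construct sets $P_k(p)\subset\{1,\dots,\lfloor\Theta^a\rfloor\}$, for $p\in Y_k$, such that
\begin{enumerate}
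\item $P_k(p)$ has exactly $\lfloor t_k(p)^a\rfloor$ elements;
\item $P_k(p)\subset P_{k+1}(p^+)$;
\item neighbours in $Y_k$ have disjoint palettes.
\end{enumerate}
We start at a level consisting of one point, where any set of the right size will do, and proceed downwards. Suppose that level $k+1$ is done. Treat the points of $Y_k$ in order of increasing $t_k$. When we reach $p$, put $t=t_k(p)$ and $T=t_{k+1}(p)$. Each neighbour $q$ that has already been treated satisfies $t_k(q)\leq t$. Summing over these neighbours, and using \eqref{budget} and convexity, we get
$$t^a+\sum_qt_k(q)^a\leq t^a+at^{a-1}(T-t)\leq T^a\leq t_{k+1}(p^+)^a.$$
The integer part is superadditive. So $P_{k+1}(p^+)$ contains at least $\lfloor t^a\rfloor$ colours used by none of these neighbours. We take $\lfloor t^a\rfloor$ of them as $P_k(p)$.

\emph{The colouring.} Since $\theta\geq1$, the palette $P_0(x)$ is non-empty. Give $x$ any colour from it. By (2), this colour belongs to the palette of every ancestor of $x$.

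Let $x,y$ be an $\ep$-folded pair of the given class. Then $Ls_k\leq d(x,y)<2Ls_k$ for some $k\geq0$. Let $p,q$ be the ancestors of $x,y$ in $Y_k$. We have
$$(L-8)s_k\leq d(p,q)\leq(2L+8)s_k.$$
As $\ep\,d(x,y)\geq40s_k$, we also have
$$d(p,q)-|f(p)-f(q)|>\ep\,d(x,y)-16s_k\geq\frac\ep2\bigl(d(x,y)+8s_k\bigr)\geq\frac\ep2\,d(p,q).$$
Thus $p$ and $q$ are neighbours. By (3), $x$ and $y$ have different colours.
\end{proof}

\section{Unfolding at a single scale}\label{S:unfold}

In this section and the next, $(X,d,f)$ is a finite space with a density of exponent $\kappa$ and values in $[1,\Theta]$. The scale $r$ ranges over the integer powers of $2$. A pair $x,y$ is \emph{folded at scale $r$} if it is $\frac12$-folded and $2r\leq d(x,y)<4r$.

\begin{lemma}\label{unfold}
There are maps $\Psi_r:X\to\ell^2(X)$ and a number $\Lambda=C(1+\log\Theta)\geq1$ such that
\begin{enumerate}
\item $|\Psi_r(x)|\leq1$, and $\Psi_r(x)$ is supported in $B(x,r)$;
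\item $|\Psi_r(x)-\Psi_r(y)|\geq1$ if $x,y$ is folded at scale $r$;
\item $\sum_rr\,|\Psi_r(x)-\Psi_r(y)|\leq\Lambda\,d(x,y)$ for all $x,y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put
$$\gamma_r(x)=\log\frac{\theta(x,5r)}{\theta(x,r/8)},\qquad\gamma_r^*(x)=\log\frac{\theta(x,8r)}{\theta(x,r/16)}.$$
The sum of the $\gamma_r^*$ telescopes, and we get
\begin{equation}\label{tele}
\sum_r\gamma_r^*(x)\leq7\log\Theta.
\end{equation}

\emph{Active points.} Fix $r$. Call $x$ \emph{active} if $\gamma_r(x)\geq c_0$, where $c_0=\log(1+40^{-\kappa}/10)$. A pair $x,y$ folded at scale $r$ contains an active point. To see this, label it so that $\theta(y,r/8)\geq\theta(x,r/8)$. Then (G), with $\ep=1/2$ and radii $r/8$ and $5r$, shows that $x$ is active.

Let $\delta\leq1/32$ and $d(x,z)\leq2\delta r$. Two applications of (P) give
$$\theta(z,5r)\leq(1+\delta)^\kappa\,\theta(x,8r),\qquad\theta(x,r/16)\leq(1-16\delta)^{-\kappa}\,\theta(z,r/8).$$
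Fix $\delta=\delta(\kappa)$ so small that these imply $\gamma_r(z)\leq\gamma_r^*(x)+c_0/2$. Then
$$\gamma_r(z)\leq2\gamma_r^*(x)\quad\text{whenever $z$ is active and }d(x,z)\leq2\delta r.$$
Define
$$\lambda(x)=\max_{z\text{ active}}\ \gamma_r(z)\Bigl(1-\frac{d(x,z)}{\delta r}\Bigr)_+,$$
with $\lambda=0$ if there is no active point. If $d(x,y)\leq\delta r$, only points within $2\delta r$ of $x$ contribute to $\lambda(x)$ and $\lambda(y)$. In that case, therefore,
\begin{equation}\label{lambda}
\lambda(x),\lambda(y)\leq2\gamma_r^*(x),\qquad|\lambda(x)-\lambda(y)|\leq2\gamma_r^*(x)\,\frac{d(x,y)}{\delta r}.
\end{equation}

\emph{The map.} Let $P\subset X$ be given by Lemma~\ref{net}, with weight $t=\theta(\cdot,r/8)$ and separation $r/4$. For $p\in P$ put
$$\nu_p=t(p)\Big/\sum_{q\in P\cap B(p,2r)}t(q).$$
For every $x\in X$ we have
\begin{equation}\label{nu}
\sum_{p\in P\cap B(x,r)}\nu_p\leq1,\qquad\nu_{x^+}\geq40^{-\kappa}e^{-\gamma_r(x)}.
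\end{equation}
The first inequality holds because $B(x,r)\subset B(p,2r)$ for each $p$ in the sum. For the second, $t(x^+)\geq\theta(x,r/8)$, and by (P) the denominator is at most $40^\kappa\theta(x,5r)$.

For a constant $b$ to be chosen, define a vector $\Phi(x)\in\ell^2(P)\subset\ell^2(X)$ by
$$\Phi(x)_p=\sqrt{\nu_p}\,\bigl(e^{u_p(x)}-1\bigr),\qquad u_p(x)=b\,\lambda(x)\Bigl(1-\frac{d(x,p)}r\Bigr)_+.$$
Let $\Psi_r=\Phi/\max(1,|\Phi|)$. Assertion (1) is clear.

If $x$ is active and $\gamma=\gamma_r(x)$, then $\lambda(x)\geq\gamma\geq c_0$. By \eqref{nu},
$$\Phi(x)_{x^+}\geq40^{-\kappa/2}e^{-\gamma/2}\bigl(e^{3b\gamma/4}-1\bigr).$$
Choose $b=b(\kappa)$ so that the right side is at least $1$ for all $\gamma\geq c_0$. Then $|\Psi_r|=1$ at active points. For a pair folded at scale $r$, the vectors $\Psi_r(x)$ and $\Psi_r(y)$ have disjoint supports and one of them is a unit vector. This proves (2).

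\emph{The Lipschitz bound.} Let $d(x,y)\leq\delta r$. By \eqref{lambda}, $|u_p(x)-u_p(y)|\leq\tau$ for all $p$, where $\tau=C\gamma_r^*(x)d(x,y)/r$. Hence
$$|\Phi(x)_p-\Phi(y)_p|\leq(e^\tau-1)\bigl(\Phi(x)_p+\sqrt{\nu_p}\bigr).$$
The left side vanishes unless $p\in B(x,r)\cup B(y,r)$. So \eqref{nu} gives
$$|\Phi(x)-\Phi(y)|\leq(e^\tau-1)\bigl(|\Phi(x)|+\sqrt2\bigr).$$
It follows that
$$|\Psi_r(x)-\Psi_r(y)|\leq\frac{2|\Phi(x)-\Phi(y)|}{\max(1,|\Phi(x)|)}\leq5(e^\tau-1).$$
The left side is also at most $2$, so it is at most $C\tau$. By \eqref{tele}, the scales $r\geq d(x,y)/\delta$ contribute at most $C\log\Theta\cdot d(x,y)$ to the sum in (3). By (1), the other scales contribute at most $4d(x,y)/\delta$.
\end{proof}

\section{Proof of Theorem~\ref{embed}}\label{S:embed}

We now project each $\Psi_r$ to a space of low dimension. This has to be done so that the coarser scales do not cancel it.

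\begin{lemma}\label{project}
There is an integer $D\leq C(1+\log\Theta)$ with the following property. For every scale $r$ and every $3\Lambda$-Lipschitz map $u:X\to\R^D$, there is a $3$-Lipschitz map $T_r:\ell^2(X)\to\R^D$ with $T_r(0)=0$ such that $\tilde u=u+r\,T_r\circ\Psi_r$ satisfies
$$|\tilde u(x)-\tilde u(y)|\geq r/100$$
for all pairs folded at scale $r$.
\end{lemma}

\begin{proof}
Write $\Psi=\Psi_r$. Put $\eta=1/(1200\Lambda)$, and let $N\subset X$ be a maximal $\eta r$-separated set. Let $\Gamma:\ell^2(X)\to\R^D$ be a Gaussian matrix as in \eqref{gauss}.

Consider an ordered pair $p,q\in N$ with $d(p,q)\leq5r$, where $p=q$ is allowed, and put $v=\Psi(p)-\Psi(q)$. Let $E_{pq}$ be the event that one of the inequalities
\begin{equation}\label{good}
|\Gamma\Psi(p)|\leq2|\Psi(p)|,\qquad|\Gamma v|\leq2|v|,\qquad|u(p)-u(q)+r\Gamma v|\geq r|v|/25
\end{equation}
fails. Its probability is at most $3\cdot2^{-D}$. It depends only on the columns of $\Gamma$ indexed by $B(p,6r)$. So it is independent of the family of all $E_{p'q'}$ with $d(p,p')\geq12r$.

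The remaining events have $p',q'\in B(p,17r)$. By (P) and $\theta\geq1$, this ball contains at most $(36/\eta)^\kappa\Theta$ points of $N$. We may thus take $\Delta=(36/\eta)^{2\kappa}\Theta^2$ in the local lemma. For $D=\lceil\log_2(3e\Delta)\rceil\leq C(1+\log\Theta)$, we obtain a matrix $\Gamma$ for which \eqref{good} holds for all these pairs.

If $p,q\in N$ and $d(p,q)>5r$, then $\Psi(p)$ and $\Psi(q)$ are orthogonal. In that case
$$|\Gamma\Psi(p)-\Gamma\Psi(q)|\leq2|\Psi(p)|+2|\Psi(q)|\leq2\sqrt2\,|\Psi(p)-\Psi(q)|.$$
So $\Gamma$ is $3$-Lipschitz on $\Psi(N)\cup\{0\}$. Let $T_r$ be a Kirszbraun extension of its restriction to this set.

Let $x,y$ be folded at scale $r$, and choose $p,q\in N$ within $\eta r$ of $x,y$. Then $d(p,q)\leq5r$. By Lemma~\ref{unfold},
$$|\Psi(p)-\Psi(q)|\geq1-2\Lambda\eta\geq1/2.$$
Hence $|\tilde u(p)-\tilde u(q)|\geq r/50$ by \eqref{good}. As $\tilde u$ is $6\Lambda$-Lipschitz, we conclude that $|\tilde u(x)-\tilde u(y)|\geq r/50-12\Lambda\eta r=r/100$.
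\end{proof}

We can now prove Theorem~\ref{embed}, for any space with a density. Suppose first that $X$ is finite. Only finitely many scales $r=2^i$ carry folded pairs. Divide them into twelve groups according to $i\bmod12$.

Within the $l$-th group, apply Lemma~\ref{project} successively from the largest scale to the smallest, taking for $u$ the sum of the terms already constructed. This is permitted because, by Lemma~\ref{unfold}(3), every such sum is $3\Lambda$-Lipschitz. We obtain a $3\Lambda$-Lipschitz map
$$G_l=\sum_rr\,T_r\circ\Psi_r:X\to\R^D.$$
Let $x,y$ be folded at a scale $r$ of this group. The terms of smaller scale change $G_l(x)-G_l(y)$ by at most $6r\sum_{j\geq1}2^{-12j}<r/200$. So
$$|G_l(x)-G_l(y)|\geq r/200\geq d(x,y)/800.$$
Put $G=400(G_1,\dots,G_{12})$. It is $C\Lambda$-Lipschitz, and $|G(x)-G(y)|\geq d(x,y)/2$ for every $\frac12$-folded pair. For every other pair, $|f(x)-f(y)|\geq d(x,y)/2$. This proves the theorem for finite $X$.

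In general, fix $x_0\in X$. Construct $G$ on each finite subset containing $x_0$, and translate it so that $G(x_0)=0$. The dimension and the constants do not depend on the subset. By Tychonoff's theorem a subnet converges pointwise on $X$, and the limit satisfies the same inequalities. \qed

\section{The limiting metric and its Hausdorff measure}\label{S:limit}

We now prove Theorem~\ref{limit}. Embed $M$ isometrically in some $\R^n$. This changes the mean curvature vectors by a bounded amount. So the immersions $f_j$ fall under (b) with a fixed $h$, or under (c), and their numbers $\Theta$ are bounded. In this section the constants do not depend on $j$.

\subsection{Construction of the limit}
By Theorem~\ref{pieces} with $\ep=1/2$, $\si_j$ is a union of a bounded number of closed sets of diameter at most $2\diam M$. Since $\si_j$ is connected, its diameter is bounded.

Identify $\si_j$ with its image under the map $(f_j,G_j)$ of Theorem~\ref{embed}. After translating the $G_j$, these images lie in a fixed compact subset of $M\times\R^D$. The functions $d_j$ are uniformly Lipschitz for the Euclidean distance, and we extend them with the same Lipschitz constant. Pass to a subsequence so that $\si_j\to X$ in the Hausdorff sense, $d_j\to d$ uniformly on compact sets, and $\mu_j\to\mu$ weakly.

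Then $d$ is a metric on $X$, bi-Lipschitz equivalent to the Euclidean one, and we have measured Gromov--Hausdorff convergence. In particular $(X,d)$ is geodesic. The limit map $f$ is the projection to $M$. For each $\ep$, the sets given by Theorem~\ref{pieces} converge along a further subsequence to finitely many closed sets, which cover $X$ and satisfy the same inequality. This proves (1). It also shows that $f$ has finite fibres.

\subsection{Lengths and measures}
Given $\ep$, partition a Borel set $E$ into finitely many Borel sets $E_i$ on which $f$ is $(1+\ep)$-bi-Lipschitz. The right side of \eqref{area} equals $\sum_i\HH^s(f(E_i))$, which lies between $(1+\ep)^{-s}\HH^s(E)$ and $\HH^s(E)$. Letting $\ep\to0$ gives \eqref{area}. Hence, for Borel functions $g\geq0$,
\begin{equation}\label{change}
\int_Xg\,d\HH^s=\int_M\sum_{x\in f^{-1}(y)}g(x)\,d\HH^s(y).
\end{equation}
The length of a continuous curve $c$ in a metric space, finite or not, equals $\int\#c^{-1}(x)\,d\HH^1(x)$, by \cite[2.10.13]{fe}. So \eqref{change} with $s=1$ shows that $c$ and $f\circ c$ have the same length. This proves (2).

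\subsection{Ahlfors regularity}
We claim that
\begin{equation}\label{ahlfors}
C^{-1}r^m\leq\mu_j(B(x,r))\leq Cr^m\qquad\text{for }x\in\si_j,\quad0<r\leq\diam\si_j.
\end{equation}
In case (b) this follows from $1\leq\theta\leq\Theta$ and the diameter bound. In that case we also have $\mu_j(\si_j)\geq w(m/h)$. As the upper bound holds for all $r$, the diameters do not tend to zero.

In case (c) the upper bound follows from \eqref{comp}. For the lower bound, fix an integer $k\geq\sup_j\int|H_j|^2$, the mean curvature being taken in $\R^n$. Along a minimising geodesic of length $r/2$ from $x$ we can place $k$ disjoint balls of radius $s=r/(4k)$, all inside $B(x,r)$. One of them, say $B$, has $\int_B|H_j|^2\leq1$. From $\theta\geq1$ and \eqref{comp} we get $\pi\leq\frac54(s^{-2}\mu_j(B)+1)$. So $\mu_j(B)\geq s^2$, and the claim follows.

If $X$ is not a point, \eqref{ahlfors} passes to the limit. By the usual covering argument, $\mu=\vartheta\,\HH^m$ for a Borel function $\vartheta$ lying between two positive constants.

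\subsection{Rectifiability and integrality}
Call $U=O\times O'$ a \emph{box} if $O\subset\R^n$ and $O'\subset\R^D$ are open balls with rational centres and radii, and $X$ does not meet $\bar O\times\partial O'$. Since $X$ is compact and $f$ has finite fibres, each $x\in X$ lies in a box which contains no other point of its fibre.

Fix a box $U$. For large $j$, $\si_j$ does not meet $\bar O\times\partial O'$ either. So $f_j:\si_j\cap U\to O$ is a proper immersion. These immersions define integral varifolds in $O$ with bounded mass and first variation, whose weights converge to $f_*(\mu|_U)$. By Allard's theorem, this measure is $\HH^m$ on a countably rectifiable set, multiplied by an integer-valued function. By \eqref{change}, its density at $y$ with respect to $\HH^m$ is
$$\sum_{x\in U\cap f^{-1}(y)}\vartheta(x).$$
Hence this sum is an integer for $\HH^m$-almost every $y$, and $f(X\cap U)$ is countably rectifiable.

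There are only countably many boxes, and by \eqref{area} the preimage of a null set is null. So $\vartheta$ is an integer almost everywhere. Finally, by (1), $X$ is a finite union of bi-Lipschitz images of subsets of $f(X)$, so it is countably rectifiable. This completes the proof of Theorem~\ref{limit}. \qed

\section{Examples}\label{S:ex}

\begin{proof}[Proof of Theorem~\ref{sharp}]
There are constants $q\geq3$ and $C_0$, and connected $q$-regular bipartite graphs with an arbitrarily large number $k$ of vertices, such that
\begin{equation}\label{expander}
\sum_v|F(v)-\bar F|^2\leq C_0\sum_{v\sim v'}|F(v)-F(v')|^2
\end{equation}
for every map $F$ from the vertex set $V$ to Hilbert space, where $\bar F$ is the mean of $F$ (see~\cite{hlw}). By K\"onig's theorem the edges split into $q$ perfect matchings.

Fix disjoint closed segments $I_1,\dots,I_q$ in $\C\setminus\{0\}$. For each vertex take a copy of $\C P^1$ slit along these segments. Glue two copies crosswise along $I_i$ when their vertices are paired by the $i$-th matching. This gives a connected Riemann surface $S$ and a meromorphic function $\zeta$ of degree $k$ on it. The genus $g$ of $S$ satisfies $2g-2=(q-2)k$. We identify $V$ with $\zeta^{-1}(0)$.

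The divisor $q\,\zeta^*(\infty)$ has degree $qk\geq2g+1$, so it is very ample. Hence there is a meromorphic function $u$, with poles bounded by this divisor, such that $du\neq0$ at each ramification point of $\zeta$. For $\eta>0$, the map $f=(\zeta,\eta u)$ gives two holomorphic immersions.

The first is a proper immersion $S\setminus\zeta^{-1}(\infty)\to\C^2$. The preimage of a ball of radius $R$ has area at most $(\deg\zeta+\deg u)\pi R^2$. So it falls under (a), with $\Theta\leq(q+1)k$. The second is an immersion $S\to\C P^1\times\C P^1=S^2\times S^2\subset\R^6$. It has area at most $4\pi(q+1)k$ and is minimal in $S^2\times S^2$. So it falls under both (b) and (c), with $\Theta\leq Ck$.

For either immersion and small $\eta$, the distance $d$ on $V$ is comparable to the graph distance, with constants independent of $k$. For the upper bound, lift fixed loops based at $0$, each of which crosses just one slit once. For the lower bound, note that $\zeta$ does not increase lengths. As long as a path meets only the slit $I_i$, it stays within two adjacent sheets. To reach a slit from $0$, or from a different slit, takes a definite length.

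As $\eta\to0$ the diameter of $f(V)$ tends to zero. So for small $\eta$ any two points of $V$ are $\frac12$-folded, and $k$ sets are needed in Theorem~\ref{pieces}.

Now let $F$ be a non-contracting, $\alpha$-Lipschitz map from $V$, with the graph distance, to Hilbert space. We argue as in \cite{llr,abn}. By \eqref{expander}, half of the vertices are mapped into a ball of radius $C\alpha$. A ball of radius $t=\log k/(2\log q)$ in the graph has at most $q\sqrt k$ vertices. So this half contains a $t$-separated set with at least $\sqrt k/(2q)$ points. For large $k$ it follows that $\alpha\geq ct$. If the target is $\R^D$, a comparison of volumes gives
$$\sqrt k/(2q)\leq(1+C\alpha/t)^D.$$
This yields the bound on $D$.
\end{proof}

Products with $\R^{m-2}$, or with a flat torus, give the same examples for (a) and (b) in every dimension.

\begin{proof}[Proof of Theorem~\ref{noparam}]
Let $T=\R^m/\Z^m$, and let $T_j\subset T$ be subtori of dimension $m-2$ whose volumes tend to infinity. The quotient $T/T_j$ is a flat $2$-torus. The map $T\to T/T_j$ is a trivial bundle, and locally it is an orthogonal projection.

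Let $\zeta_j:S\to T/T_j$ be a double cover branched at two points, so that $S$ has genus two. Let $u_j:S\to\C$ be a smooth function which is a holomorphic coordinate near each ramification point. The immersion $(\zeta_j,\eta u_j)$ is minimal near these points. Away from them it converges smoothly to a totally geodesic immersion as $\eta\to0$.

The fibre product of $T$ and $S$ over $T/T_j$ is diffeomorphic to $\si=S\times\R^{m-2}/\Z^{m-2}$. Map it to $T\times\C/\Z^2$ by $f_j(x,z)=(x,\eta_ju_j(z))$. Locally, this is the product of the above surface with $\R^{m-2}$. So for $\eta_j$ small enough, $|H_j|\leq1/j$ and the volume is at most $3$.

The first component $p_j:\si\to T$ is a double cover, branched along two cosets of $T_j$. Put $s=1/100$, and let $B_t$ denote the ball of radius $t$ about $0$ in $T$. The volume of the branch set tends to infinity. So, after translating $f_j$, we may assume that it meets $B_s$ in $k_j$ parallel discs with $k_j\to\infty$.

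For $t\leq5s$, let $Z_j(t)\subset T$ be the product of the open discs of radius $t$ about $0$ parallel and normal to $T_j$. Then $B_t\subset Z_j(t)\subset B_{2t}$. The set $p_j^{-1}(Z_j(t))$ is the product of a disc with a branched double cover of a $2$-disc. For $t=s$ this cover has first Betti number $k_j-1$. Its complement in the cover for $t=5s$ has no compact component, so the inclusion is injective on first homology. Thus the map
\begin{equation}\label{rank}
H_1\bigl(p_j^{-1}(Z_j(s));\R\bigr)\to H_1\bigl(p_j^{-1}(Z_j(5s));\R\bigr)
\end{equation}
has rank $k_j-1$.

Suppose that $p_j\circ\varphi_j\to p$ uniformly along a subsequence. Choose a compact submanifold with boundary $W\subset\si$ such that $p^{-1}(\bar B_{3s})\subset W\subset p^{-1}(B_{4s})$. For large $j$,
$$p_j^{-1}(Z_j(s))\subset\varphi_j(W)\subset p_j^{-1}(Z_j(5s)).$$
So \eqref{rank} factors through the finite-dimensional space $H_1(W;\R)$. This contradicts $k_j\to\infty$.
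\end{proof}

If the $T_j$ become dense in $T$ and $\eta_j\to0$ fast enough, the intrinsic diameters of the fibres of $p_j$ tend to zero. The limit space is then $T$, with $\vartheta=2$. So the multiplicity in Theorem~\ref{limit}(3) cannot be omitted.

\appendix
\section{Varifolds and local statements}\label{S:var}

Let $\si$ be the connected support of an integral $m$-varifold in $\R^n$ with weight $\mu$, whose first variation is bounded by $h\mu$. Let $f$ be the inclusion. The geodesic distance $d$ on $\si$ is finite and continuous, by \cite[6.8]{me}. To prove Lemma~\ref{monot} in cases (a) and (b), we need only check \eqref{weak} and the bound $\theta\geq1$.

For $\delta>0$, let $\rho_\delta(y)$ be the infimum of $\sum|z_i-z_{i-1}|$ over finite chains in $\si$ from $x$ to $y$ whose steps have length at most $\delta$. This function is finite and locally $1$-Lipschitz for the Euclidean distance. It is at least $\sigma$, with equality near $x$. By the Arzel\`a--Ascoli theorem, $\rho_\delta$ increases to $\rho$ as $\delta\to0$.

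The first variation formula holds for compactly supported Lipschitz fields, by \cite[Theorem A]{me}. So \eqref{weak}, and hence \eqref{mono}, hold with $\rho_\delta$ in place of $\rho$. The varifold has density at least one at every point of its support. It follows that $\mu\{\rho_\delta<r\}\geq w(r)$ for all $r$.

Now let $\delta\to0$. Dominated convergence gives \eqref{weak} for $\rho$. We also get $\mu\{\rho\leq r\}\geq w(r)$ for all $r$, and so $\theta\geq1$ by the continuity of $w$. Theorems~\ref{pieces} and~\ref{embed} follow.

The results also localise. Suppose that the varifold is defined only in an open set $U$ and has finite mass. Let $0<r_0<m/h$, and let $X$ be the set of points of $\si$ at distance greater than $r_0$ from $\R^n\setminus U$. Make $w$ constant from $r_0$ onwards. The proof of \eqref{mono} then uses \eqref{measures} only for $t<r_0$, where it is valid for $x\in X$. So $\theta$ is a density on $X$, and Theorems~\ref{pieces} and~\ref{embed} hold for $X$ with $\Theta=\mu(U)/w(r_0)$.

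\begin{thebibliography}{99}

\bibitem{abn} I. Abraham, Y. Bartal and O. Neiman, \emph{Advances in metric embedding theory}, Adv. Math. 228 (2011).

\bibitem{al} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972).

\bibitem{as} N. Alon and J. Spencer, \emph{The probabilistic method}, Wiley.

\bibitem{bz} Y. Bi and J. Zhou, \emph{Bi-Lipschitz regularity of 2-varifolds with the critical Allard condition}, arXiv:2212.03043.

\bibitem{bm} L. Birbrair and T. Mostowski, \emph{Normal embeddings of semialgebraic sets}, Michigan Math. J. 47 (2000).

\bibitem{bo} J. Bourgain, \emph{On Lipschitz embedding of finite metric spaces in Hilbert space}, Israel J. Math. 52 (1985).

\bibitem{cl} J. Chen and Y. Li, \emph{Bubble tree of branched conformal mappings and applications to the Willmore functional}, Amer. J. Math. 136 (2014).

\bibitem{fe} H. Federer, \emph{Geometric measure theory}, Springer, 1969.

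\bibitem{fs} E. Florit-Simon, \emph{Equivalence of intrinsic and extrinsic area bounds for minimal surfaces}, arXiv:2605.06468.

\bibitem{gs} S. Gadgil and H. Seshadri, \emph{Surfaces of bounded mean curvature in Riemannian manifolds}, arXiv preprint, November 2008.

\bibitem{gw} C.-Y. Guo and M. Williams, \emph{Geometric function theory: the art of pullback factorization}, arXiv:1611.02478.

\bibitem{hlw} S. Hoory, N. Linial and A. Wigderson, \emph{Expander graphs and their applications}, Bull. Amer. Math. Soc. 43 (2006).

\bibitem{jl} W. B. Johnson and J. Lindenstrauss, \emph{Extensions of Lipschitz mappings into a Hilbert space}, Contemp. Math. 26 (1984).

\bibitem{jo} P. W. Jones, \emph{Lipschitz and bi-Lipschitz functions}, Rev. Mat. Iberoamericana 4 (1988).

\bibitem{klmn} R. Krauthgamer, J. R. Lee, M. Mendel and A. Naor, \emph{Measured descent: a new embedding method for finite metrics}, Geom. Funct. Anal. 15 (2005).

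\bibitem{ku} K. Kurdyka, \emph{On a subanalytic stratification satisfying a Whitney property with exponent 1}, Lecture Notes in Math. 1524, Springer, 1992.

\bibitem{ko} K. Kurdyka and P. Orro, \emph{Distance g\'eod\'esique sur un sous-analytique}, Rev. Mat. Univ. Complut. Madrid 10 (1997).

\bibitem{la} T. J. Laakso, \emph{Plane with $A_\infty$-weighted metric not bi-Lipschitz embeddable to $\R^n$}, Bull. London Math. Soc. 34 (2002).

\bibitem{llr} N. Linial, E. London and Y. Rabinovich, \emph{The geometry of graphs and some of its algorithmic applications}, Combinatorica 15 (1995).

\bibitem{me} U. Menne, \emph{Sobolev functions on varifolds}, arXiv:1509.01178.

\bibitem{nn} A. Naor and O. Neiman, \emph{Assouad's theorem with dimension independent of the snowflaking}, Rev. Mat. Iberoam. 28 (2012).

\bibitem{si} L. Simon, \emph{Existence of surfaces minimizing the Willmore functional}, Comm. Anal. Geom. 1 (1993).

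\bibitem{sz} J. Sun and J. Zhou, \emph{A Gromov--Hausdorff convergence theorem of surfaces in $\R^n$ with small total curvature}, arXiv:1904.02590.

\bibitem{to} P. Topping, \emph{Relating diameter and mean curvature for submanifolds of Euclidean space}, Comment. Math. Helv. 83 (2008).

\bibitem{ya} S.-T. Yau, \emph{Isoperimetric constants and the first eigenvalue of a compact Riemannian manifold}, Ann. Sci. \'Ecole Norm. Sup. 8 (1975).

\end{thebibliography}

\end{document}
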